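\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\epsilon}
\newcommand{\bX}{\mathbf X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\dimH}{\dim_{\mathrm H}}

\begin{document}

\title{Stable Curved Kakeya Estimates in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a single perturbation $q$, arbitrarily small in any prescribed $C^r$ norm, such that for every smooth H\"ormander-type phase function $\phi$ in $\R^n$, the curved Kakeya sets of $\phi-q$ have Hausdorff dimension $n$. In fact every $s$-dimensional set of curves of $\phi-q$ has a union of dimension exactly $\min(s+1,n)$. If $\phi$ ranges over a $\sigma$-compact class, such as the real analytic phases, then $q$ can be taken smooth. Full dimension was previously known only for special families, and none of these was known to be stable under perturbation. The proof combines the linear Kakeya theorem in high dimensions, which we use to freeze time, with a new projection estimate for a zero-dimensional set of parameters.
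\end{abstract}

\maketitle

\section{Introduction}

\subsection{Curved Kakeya in $\R^n$ beyond special families}

Kakeya problems for curves entered harmonic analysis through Bourgain's work on H\"ormander's oscillatory integral operators \cite{Bou91}, and Wisewell \cite{Wis05} made them a subject of their own. Let $n\ge3$ and $d=n-1$, and write $B_r$ for the closed ball of radius $r$ about the origin in $\R^d$. Let $\bX$ be the set of smooth maps $X:B_2\times[-1,1]\times B_1\to\R^d$ for which
\begin{align}\label{eq:bilip}
|X(v,t,\xi)-X(v',t,\xi)|\ge c_X|v-v'|
\end{align}
holds with some $c_X>0$. This is an open set in the $C^\infty$ topology. Each parameter $z=(v,\xi)\in\cZ:=B_1\times B_1$ gives a curve with direction $\xi$,
\begin{align}
\ell_z(t)=(X(v,t,\xi),t),\qquad t\in[0,1].
\end{align}
After localizing and rescaling, every H\"ormander-type phase $\phi(x,t,\xi)$ defines such a family through the equation $\nabla_\xi\phi(X,t,\xi)=v$. A \emph{translation-invariant} phase $\langle x,\xi\rangle+\psi(t,\xi)$ gives $X=v-\nabla_\xi\psi$. A \emph{Kakeya set} for $X$ is a set containing a curve in each direction $\xi\in B_1$.

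Straight Kakeya sets have full dimension. This is due to Wang and Zahl \cite{WZ25} in $\R^3$, and in every dimension it follows from OpenAI's recent proof of the local smoothing conjecture \cite{Ope26} (see also \cite{Wan26}). Curves can behave much worse. Under H\"ormander's conditions the optimal universal bound is $\lceil(n+1)/2\rceil$ \cite{Bou91,Wis05,BG11}, and compression to a fractional dimension also occurs \cite{Du26}.

One expects compression to be exceptional; see \cite[Section 1.9]{GGNSZ26} and \cite{Nad26}. But the estimates known to survive perturbation are far from $n$. Nadjimzadah \cite{Nad25} obtained $2.348\ldots$ for an open class of translation-invariant phases in $\R^3$. For odd $n$, Guo, Liu and Xi \cite{GLX25} obtained $(n+1)/2+d_n$, with $0<d_n<1/2$, for an open dense set of phases. The result closest to ours is \cite{Nad26}, which deduces full dimension from the linear Kakeya conjecture for a dense set of families. Those families are polynomial in $t$, with a leading coefficient that depends only on the direction and determines it. They form a meager, Haar null set, and a general smooth perturbation destroys their structure.

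We prove the optimal bound for families which may be perturbed by any smooth function. The conclusion does not even require distinct directions.

\begin{definition}
A family of curves is \emph{incompressible} if every nonempty set $Z\subset\cZ$ satisfies
\begin{align}
\dimH\bigcup_{z\in Z}\ell_z=\min(\dimH Z+1,\,n).
\end{align}
\end{definition}

The parameters of a Kakeya set project onto $B_1$, so Kakeya sets of an incompressible family have Hausdorff dimension $n$. The family of straight lines is not incompressible, since a plane contains two dimensions' worth of lines.

Let $\cQ$ be the space of real polynomials $Q(\xi)$ of degree at most $2$ with $Q(0)=0$. We identify it with $\R^D$ through the monomial basis $e_1,\dots,e_D$. Fix $g_*\in\N$ so large that each $Q\in\cQ_0:=[0,2^{-g_*}]^D$ has $|\nabla Q|\le1/2$ and $\|\nabla^2Q\|\le1/2$ on $B_1$. For a map $q:[-1,1]\to\cQ_0$, define
\begin{align}
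X^q(v,t,\xi)=X(v+\nabla q_t(\xi),t,\xi).
\end{align}
If $X$ comes from a phase $\phi$, then $X^q$ comes from $\phi-q_t(\xi)$. This phase inherits H\"ormander's conditions and the signature of $\phi$ when $q$ is small in $C^1$.

For dyadic $\delta$, a finite set $L\subset\cZ$ satisfies the \emph{ball condition} at scale $\delta$ if each dyadic cube of side $r\in[\delta,1]$ contains at most $(r/\delta)^d$ points of $L$. Direction-separated sets satisfy it up to a constant.

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\ge3$, $r\in\N$ and $0<\eta\le1/2$.
\begin{enumerate}
\item[(a)] There is a $C^r$ map $q:[-1,1]\to\cQ_0$ with $\|q\|_{C^r}<\eta$ such that $X^q$ is incompressible for every $X\in\bX$.
\item[(b)] If $\cK\subset\bX$ lies in a $\sigma$-compact subset of $C^\infty$, there is a $C^\infty$ map $q:[-1,1]\to\cQ_0$ with $\|q\|_{C^r}<\eta$ such that $X^q$ is incompressible for every $X\in\cK$.
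\end{enumerate}
In both cases there is a set $\cT\subset[0,1]$ with $|\cT|\ge1-\eta$ for which the following discretized estimate holds. Given such an $X$ and $\eps,A>0$, let $\delta=2^{-U}$ with $U\in\N$ sufficiently large. Suppose $L\subset\cZ$ satisfies the ball condition, $E\subset\R^n$ is a union of $\delta$-cubes, and the curves of $X^q$ satisfy
\begin{align}
|\{t\in\cT:\ell_z(t)\in E\}|\ge U^{-A}\qquad\text{for each }z\in L.
\end{align}
Then
\begin{align}\label{eq:main}
|E|\ge\delta^\eps(\delta^{n-1}\#L).
\end{align}
\end{theorem}

Part (b) applies, for instance, to all real analytic families at once, including those with the worst compression. It also gives two senses in which full dimension is common among smooth families.

\begin{corollary}\label{cor:generic}
Let $\Psi=C^\infty([-1,1]\times B_1)$, viewed as the space of translation-invariant phases.
\begin{enumerate}
\item[(i)] Every compact subset of $\Psi$ has arbitrarily small translates consisting entirely of incompressible phases. Hence the incompressible phases in any nonempty open subset of $\Psi$ do not form a Haar null set.
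\item[(ii)] For all families in a residual subset of $\bX$, or of $\Psi$, and all nonempty $Z\subset\cZ$, the union $\bigcup_{z\in Z}\ell_z$ has packing dimension at least $\min(\dimH Z+1,n)$.
\end{enumerate}
\end{corollary}

For Kakeya sets alone, (ii) could also be derived from \cite{Nad26} by the same category argument.

We do \emph{not} prove that Hausdorff dimension $n$ holds on an open dense subset of $\bX$. Our perturbation is specially constructed, it is not analytic, and the proof needs it to be less regular than $X$. The only deep input is the linear Kakeya maximal estimate in all dimensions (Theorem \ref{thm:kakeya}), which rests on the preprint \cite{Ope26}.

\subsection{The sparse projection estimate}

The new ingredient concerns a single time $t_0\in[-1,1]$ and the nonlinear projections
\begin{align}\label{eq:PQ}
P_Q(v,\xi)=X(v+\nabla Q(\xi),t_0,\xi),\qquad Q\in\cQ_0.
\end{align}
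Kaufman's argument \cite{Kau68} shows that $P_Q$ is nearly injective on $L$ for most $Q$ in the sense of Lebesgue measure. We need this for $Q$ drawn from a set with only $\delta^{-o(1)}$ elements.

In Section \ref{sec:geometry} we fix a set $G\subset\N$ with $\#(G\cap[1,U])\lesssim U/\log U$. Call a random polynomial $Q$ \emph{$(\eps,U)$-random} if
\begin{align}
Q=\sum_{g_*<g\le U}\ \sum_{c=1}^D2^{-g}b_{g,c}\,e_c,
\end{align}
where the digits $b_{g,c}\in\{0,1\}$ are independent, and are unbiased whenever $g\in G\cap(\eps U,U]$. The other digits may be constant.

\begin{theorem}[Sparse projection estimate]\label{thm:proj}
Let $X\in\bX$ and $0<\eps<1/10$. Let $\delta=2^{-U}$ with $U$ sufficiently large in terms of $X$ and $\eps$. Let $t_0\in[-1,1]$, and let $L\subset\cZ$ be nonempty and satisfy the ball condition. If $Q$ is $(\eps,U)$-random and $z\in L$ is chosen uniformly and independently, then
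\begin{align}
\mathbb P\Big(\#\{z'\in L:|P_Q(z')-P_Q(z)|\le\delta\}>\delta^{-4d\eps}\Big)\le2^{-U^{1/16}/2}.
\end{align}
\end{theorem}

Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ26} showed that Marstrand's theorem can hold for measures on the Grassmannian of arbitrarily small positive dimension, under a non-concentration hypothesis at every scale. Theorem \ref{thm:proj} is in the same spirit. Our maps are nonlinear and our parameters branch only at a set of scales of density zero, so we give a direct proof.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

The binary digits of $q_t$ in the positions $G$ are copied from binary digits of $t$, and its other digits vanish. At resolution $\delta$, therefore, $q$ takes only $\delta^{-o(1)}$ values, outside a small set of times where it is smoothed. There are two steps.

\begin{enumerate}
\item Take a short time interval $I$ on which the curves of $X$ are polynomials of degree $m$, up to an error $\delta$. For each value $b$, the times with $q_t\approx b$ occupy a $\delta^{o(1)}$ fraction of $I$. At those times the curves of $X^q$ agree with the polynomial curves of the constant perturbation $X^b$. By the linear Kakeya theorem in $\R^{md+1}$, their union is essentially at least as large as the set of positions of these polynomial curves at any one nearby time $t_0$.
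\item We use the \emph{same} $t_0$ for every $b$. This removes the motion of $X$, which is far larger than the perturbation. What remains is the family \eqref{eq:PQ}, and Theorem \ref{thm:proj} applies.
\end{enumerate}

The first step loses a power of the number of values of $q$, so $G$ must be sparse. Here is why a sparse set suffices in the second step. Random digits at depth $g$ displace two curves at distance $2^{-\beta}$ from each other by $2^{-\beta-g}$. So if the fibers of $P_Q$ branch at scale $2^{-\beta}$, then the image is evenly spread at scale $2^{-\beta-g}$. Large fibers branch at many scales $\beta$, and then the sums $\beta+g$ with $g\in G$ reach almost every finer scale. The ball condition leaves too few curves to do both.

\subsection{Outline of the article}

Section \ref{sec:geometry} constructs the perturbation. Section \ref{sec:notation} contains the discretization and pigeonholing lemmas, and Section \ref{sec:tools} the two geometric tools. Theorem \ref{thm:proj} is proved in Section \ref{sec:proj}, Theorem \ref{thm:main} in Section \ref{sec:main}, and Corollary \ref{cor:generic} in Section \ref{sec:generic}.

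\section{Construction of the perturbation}\label{sec:geometry}

\subsection{The set of digits}

For $U\in\N$ put $\omega=\lfloor U^{1/4}\rfloor$ and $J=\lceil(\log U)^3\rceil$. Call an integer $g\ge0$ \emph{useful} if $g+1,\dots,g+\omega$ all belong to $G$.

\begin{lemma}\label{lem:G}
There is a set $G\subset\N$ with the following properties for all large $U$.
\begin{enumerate}
\item[(i)] $\#(G\cap[1,U])\lesssim U/\log U$.
\item[(ii)] Let $\beta_1,\dots,\beta_J\in[0,U]$ be integers at mutual distance at least $10\sqrt U$. For all but $U/\log U$ integers $\alpha\in[\max_j\beta_j,U]$, one of the numbers $\alpha-\beta_j$ is useful.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $\N$ into the blocks $\{i^2+1,\dots,(i+1)^2\}$, $i\ge0$. Select the $i$th block with probability $1/\log(i+3)$, independently, and let $G$ be the union of the selected blocks. Only $O(\sqrt U)$ blocks meet $[1,U+1]$, and each has length at most $3\sqrt U$. The count in (i) has expectation $O(U/\log U)$. By McDiarmid's bounded differences inequality \cite{McD89}, it exceeds its expectation by $U/\log U$ with probability at most $\exp(-c\sqrt U/\log^2U)$.

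For (ii), fix the $\beta_j$. There are $O(J\omega\sqrt U)=o(U/\log U)$ values of $\alpha$ for which one of the intervals $(\alpha-\beta_j,\alpha-\beta_j+\omega]$ is not contained in a single block. Let $W$ be the number of $\alpha$ for which none of the blocks containing the integers $\alpha-\beta_j+1$ is selected. These $J$ blocks are distinct, so
\begin{align}
\mathbb EW\le(U+1)(1-1/\log U)^J\le1.
\end{align}
Changing one selection changes $W$ by at most $3J\sqrt U$. Hence
\begin{align}
\mathbb P\big(W>U/(2\log U)\big)\le\exp(-c\sqrt U/\log^8U).
\end{align}
There are $\exp(O(\log^4U))$ choices of the $\beta_j$. The total failure probability is summable in $U$, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

We fix such a set $G$ from now on.

\subsection{The map $q$}

A \emph{rate} is a nondecreasing function $k:\N\to\N$ with $k(U)=O(\log\log U)$ as $U\to\infty$. Write $k(\infty)\in\N\cup\{\infty\}$ for its limit. List the pairs $(g,c)\in G\times\{1,\dots,D\}$ lexicographically, and let $\nu(g,c)\ge1$ be the position of $(g,c)$ in the list. Define
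\begin{align}
\pi(g,c)=\nu(g,c)+\Big\lfloor\sum_{u=1}^g\frac1{k(u)}\Big\rfloor.
\end{align}
The map $\pi$ increases strictly along the list, so it is injective. By monotonicity of $k$ and Lemma \ref{lem:G}(i),
\begin{align}\label{eq:pi}
\pi(g,c)>\frac g{k(g)},\qquad\lim_{g\to\infty}\frac{\pi(g,c)}g=\frac1{k(\infty)}.
\end{align}

Let $r_j(t)=\lfloor2^jt\rfloor\bmod2$ be the $j$th binary digit of $t$. Let $\tilde r_j$ be its convolution with a standard nonnegative mollifier supported in $[-4^{-j},4^{-j}]$. Then $0\le\tilde r_j\le1$ and $\|\tilde r_j\|_{C^r}\lesssim_r4^{jr}$. Also $\tilde r_j=r_j$ on $[0,1]$ outside a set of measure $O(2^{-j})$.

\begin{definition}\label{def:q}
Given a rate $k$ and an integer $g_0\ge g_*$, set
\begin{align}
q_t&=\sum_{g\in G,\ g>g_0}\ \sum_{c=1}^D2^{-g}\,\tilde r_{\pi(g,c)}(t)\,e_c,\\
Q_U(t)&=\sum_{g\in G,\ g_0<g\le U}\ \sum_{c=1}^D2^{-g}\,r_{\pi(g,c)}(t)\,e_c.
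\end{align}
Both take values in $\cQ_0$. Let $\cT$ be the set of $t\in[0,1)$ at which $\tilde r_j=r_j$ for every index $j=\pi(g,c)$ with $g>g_0$.
\end{definition}

\begin{lemma}\label{lem:q}
\hfill
\begin{enumerate}
\item[(i)] If $2r<k(\infty)$ then $q\in C^r$. As $g_0\to\infty$ we have $\|q\|_{C^r}\to0$ and $|\cT|\to1$.
\item[(ii)] For $t\in\cT$ we have $|q_t-Q_U(t)|\lesssim2^{-U}$. The function $Q_U$ takes at most $2^{O(U/\log U)}$ values.
\item[(iii)] Suppose $\eps U\ge g_0$, and let $I$ be a dyadic interval of length $2^{-h}$ with $h\le\eps U/k(U)$. If $t$ is uniform on $I$, then $Q_U(t)$ is $(\eps,U)$-random.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:pi}, the series $\sum2^{-g}4^{r\pi(g,c)}$ converges when $2r<k(\infty)$. So does $\sum2^{-\pi(g,c)}$, since $\pi$ is injective. This gives (i). Part (ii) follows from the definitions and Lemma \ref{lem:G}(i). For (iii), the digits $r_j(t)$ are constant for $j\le h$, and independent and unbiased for $j>h$. The map $\pi$ is injective, and $\pi(g,c)>\eps U/k(U)\ge h$ when $\eps U<g\le U$.
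\end{proof}

The next example shows that the density $U^{-A}$ in Theorem \ref{thm:main} cannot be replaced by a power of $\delta$.

\begin{example}[Full dimension with compression at every scale]
Take Bourgain's phase in $\R^3$, for which $\psi=t\xi_1\xi_2+\frac12t^2\xi_2^2$, and let $q$ be a smooth perturbation from Theorem \ref{thm:main}(b). For each $\delta=2^{-U}$, some value $b$ is taken by $Q_U$ on a subset of $\cT$ of measure $\delta^{o(1)}$. For $|\xi|\le1/2$ choose $v=(-\xi_1,0)-\nabla b(\xi)$. At those times
\begin{align}
X^q(v,t,\xi)=-(\xi_1+t\xi_2)\,(1,t)+O(\delta),
\end{align}
so a $\delta^{o(1)}$ portion of every one of these curves lies within $O(\delta)$ of the surface $x_2=tx_1$. The Kakeya maximal operator of this smooth phase thus has $L^p$ norm at least $\delta^{-1/p+o(1)}$, as for Bourgain's phase. Yet all of its Kakeya sets have Hausdorff dimension $3$.
\end{example}

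\section{Notation, Discretization, and Pigeonholing Tools}\label{sec:notation}

\subsection{Asymptotic notation}

Implicit constants may depend on $n$, $c_X$ and $\|X\|_{C^2}$. Further dependence is shown by subscripts. The notation $o(\cdot)$ refers to $U\to\infty$ with $X$, $\eps$ and $A$ fixed. Dyadic cubes are half-open, and $\mathcal H^s_\infty$ denotes Hausdorff content.

\subsection{Discretizing a set of curves}

We use the standard discrete form of Frostman's lemma; compare \cite{FO14}.

\begin{lemma}\label{lem:frostman}
Let $Z\subset\cZ$, $0<s\le d$, and let $\delta\le1$ be dyadic. There is $L\subset Z$ satisfying the ball condition with $\#L\gtrsim\mathcal H^s_\infty(Z)\,\delta^{-s}$.
\end{lemma}

\begin{proof}
Take a maximal $L\subset Z$ having at most $(r/\delta)^s$ points in each dyadic cube of side $r\in[\delta,1]$. By maximality, every point of $Z$ lies in such a cube containing at least $\frac12(r/\delta)^s$ points of $L$. The maximal cubes of this kind are disjoint and cover $Z$. Hence $\mathcal H^s_\infty(Z)\lesssim\sum r^s\le2\delta^s\#L$.
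\end{proof}

\subsection{Typical points}

Let $L\subset\cZ$ be finite, $P:L\to\R^d$ any map, and $z\in L$. For integers $0\le\alpha,\beta\le U$, the \emph{$(\alpha,\beta)$-class} of $z$ consists of those $z'\in L$ for which $z'$ and $z$ share a dyadic $2^{-\beta}$-cube, and $P(z')$ and $P(z)$ share a dyadic $2^{-\alpha}$-cube. Let $N(\alpha,\beta)$ be its cardinality. Given a constant $C_*\ge4$, put
\begin{align}
\tilde N(\alpha,\beta)=\#\{z'\in L:|z'-z|\le C_*2^{-\beta},\ |P(z')-P(z)|\le C_*2^{-\alpha}\}.
\end{align}

\begin{lemma}\label{lem:typical}
Let $T\ge1$. Outside a set of $O_{C_*}(U^42^{-T}\#L)$ points $z\in L$, the following hold for all $\alpha\le\alpha'$ and $\beta\le\beta'$ in $[0,U]$:
\begin{align}
N(\alpha',\beta)\,N(\alpha,\beta')&\le2^TN(\alpha,\beta)\,N(\alpha',\beta'),\label{eq:sub}\\
N(\alpha,\beta)&\le2^{T+2d(\beta'-\beta)}N(\alpha,\beta'),\label{eq:lip}\\
\tilde N(\alpha,\beta)&\le2^TN(\alpha,\beta).\label{eq:double}
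\end{align}
\end{lemma}

\begin{proof}
It suffices to treat one choice of indices. Let $C$ be an $(\alpha,\beta)$-class. Let $A$ and $B$ run over the $(\alpha',\beta)$-classes and the $(\alpha,\beta')$-classes inside $C$. Inequality \eqref{eq:sub} fails on $A\cap B$ only if $\#(A\cap B)<2^{-T}\#A\,\#B/\#C$. Summing over $A$ and $B$, it fails for at most $2^{-T}\#C$ points of $C$. There are at most $2^{2d(\beta'-\beta)}$ classes $B$, which gives the same bound for \eqref{eq:lip}.

Finally, the points counted by $\tilde N(\alpha,\beta)$ lie in $O_{C_*}(1)$ classes neighboring the class of $z$, and each class neighbors $O_{C_*}(1)$ others. So $\sum_z\tilde N(\alpha,\beta)/N(\alpha,\beta)\lesssim_{C_*}\#L$, and Markov's inequality gives \eqref{eq:double}.
\end{proof}

\section{Main Tools}\label{sec:tools}

\subsection{Freezing time}

The local smoothing conjecture implies the Bochner--Riesz conjecture \cite{Sog91}, hence the restriction conjecture \cite{Tao99}, and hence the Kakeya maximal conjecture \cite{Bou91b}. So \cite{Ope26} gives the following.

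\begin{theorem}[Linear Kakeya]\label{thm:kakeya}
Let $N\ge2$ and $\eps>0$. Let $\mathbb T$ be a set of $1\times\delta$ tubes in $\R^N$ with $\delta$-separated directions, and let $F\subset\R^N$ be measurable with $|F\cap T|\ge\lambda|T|$ for all $T\in\mathbb T$. Then
\begin{align}
|F|\gtrsim_{N,\eps}\delta^\eps\lambda^N\delta^{N-1}\#\mathbb T.
\end{align}
\end{theorem}

The next lemma says that a union of polynomial curves is as large as their set of positions at one fixed time. The lift in its proof is due to Nadjimzadah \cite[Section 2]{Nad26}. We precede it by a projective transformation, as in the comparison of the Kakeya and Nikodym problems in \cite{Tao99}.

\begin{lemma}[Freezing]\label{lem:freeze}
For each $m\ge2$ there is $\delta_m>0$ such that the following holds for $\delta\le\delta_m$ and $0<\lambda\le1$. Let $\mathcal P$ be a set of polynomials $p:\R\to\R^d$ of degree at most $m$, with coefficients of norm at most $m$, whose values $p(0)$ are $\delta$-separated. Let $F\subset\R^d\times[1,2]$ be measurable. Suppose that for each $p\in\mathcal P$, the set $F$ contains the disc $(p(s)+B_\delta)\times\{s\}$ for all $s$ in a set of measure at least $\lambda$. Then
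\begin{align}
|F|\ge\delta^{1/m}\lambda^{md+1}\delta^d\#\mathcal P.
\end{align}
\end{lemma}

\begin{proof}
Let $F'$ be the image of $F$ under $(x,s)\mapsto(s^{-m}x,1/s)$, so $|F'|\le|F|$. With $\sigma=1/s$, the graph of $p$ becomes the graph of
\begin{align}
p^*(\sigma)=\sigma^mp(1/\sigma)=\sum_{j=0}^mA_j\sigma^j,\qquad A_m=p(0).
\end{align}
The set $F'$ contains the disc of radius $2^{-m}\delta$ about $p^*(\sigma)$ for a set of $\sigma\in[1/2,1]$ of measure at least $\lambda/4$.

Choose any $\rho_1,\dots,\rho_{m-1}\in\delta\mathbb Z^d\cap[0,1]^d$, and put $\rho_0=0$ and $\rho_m=A_m$. Consider the line $\sigma\mapsto(\zeta_0,\dots,\zeta_{m-1},\sigma)\in\R^{md+1}$ given by
\begin{align}
\zeta_j=A_j-\rho_j+\sigma\rho_{j+1}.
\end{align}
The sum $\sum_{j<m}\sigma^j\zeta_j$ telescopes to $p^*(\sigma)$. As $p$ and the $\rho_j$ vary, we obtain at least $\delta^{-(m-1)d}\#\mathcal P$ lines, whose slopes $(\rho_1,\dots,\rho_m)$ are bounded and $\delta$-separated. For a large constant $C_m$, define
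\begin{align}
\tilde F=\Big\{(\zeta,\sigma):|\zeta|\le C_m,\ \Big(\sum_{j<m}\sigma^j\zeta_j,\sigma\Big)\in F'\Big\}.
\end{align}
Integrating first in $\zeta_0$ gives $|\tilde F|\lesssim_m|F|$. If $c_m$ is small enough, each line carries a $1\times c_m\delta$ tube in which $\tilde F$ has density $\gtrsim_m\lambda$, and the directions of these tubes are $c_m\delta$-separated. Theorem \ref{thm:kakeya} gives
\begin{align}
|\tilde F|\gtrsim_m\delta^{1/(2m)}\lambda^{md+1}\delta^{md}\,\delta^{-(m-1)d}\#\mathcal P.
\end{align}
The constants are absorbed once $\delta$ is small in terms of $m$ and $d$.
\end{proof}

\subsection{Transversality}

Fix $t_0$ and distinct points $z=(v,\xi)$ and $z'=(v',\xi')$ of $\cZ$. Write $\Delta_Q=P_Q(z)-P_Q(z')$.

\begin{lemma}\label{lem:trans}
For $Q,Q'\in\cQ_0$ we have
\begin{align}\label{eq:T1}
|\Delta_Q-\Delta_{Q'}|\lesssim|Q-Q'|\,|z-z'|.
\end{align}
If $Q$ is uniformly distributed in a cube $\mathcal C\subset\cQ_0$ of side $a$, then for every $r>0$,
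\begin{align}\label{eq:T2}
\mathbb P(|\Delta_Q|\le r)\lesssim\Big(\frac r{a|z-z'|}\Big)^d.
\end{align}
\end{lemma}

\begin{proof}
The map $(z,Q)\mapsto P_Q(z)$ has bounded second derivatives on the convex set $\cZ\times\cQ_0$, which gives \eqref{eq:T1}.

Suppose first that $|\xi-\xi'|\le c|z-z'|$, with $c$ small in terms of $X$. Then \eqref{eq:bilip} gives $|\Delta_Q|\gtrsim|z-z'|$ for every $Q$. So either the probability vanishes, or the right side of \eqref{eq:T2} is $\gtrsim1$.

Otherwise put $e=(\xi-\xi')/|\xi-\xi'|$. For $u\in\R^d$, the symmetric matrix
\begin{align}
S(u)=ue^{\mathsf T}+eu^{\mathsf T}-\langle u,e\rangle ee^{\mathsf T}
\end{align}
satisfies $S(u)e=u$. Let $R_u\in\cQ$ have gradient $S(u)(\,\cdot-\xi')$. Then $u\mapsto R_u$ is linear and injective, $|R_u|\lesssim|u|$, and
\begin{align}
\nabla R_u(\xi')=0,\qquad\nabla R_u(\xi)=|\xi-\xi'|\,u.
\end{align}
By \eqref{eq:bilip}, if $Q$ and $Q+R_u$ both lie in $\mathcal C$, then $|\Delta_{Q+R_u}-\Delta_Q|\ge c_X|\xi-\xi'||u|$. Thus $\{Q\in\mathcal C:|\Delta_Q|\le r\}$ meets each translate of the $d$-plane $\{R_u\}$ in a set of diameter $O(r/|z-z'|)$. By Fubini's theorem its volume is $O(a^{D-d}(r/|z-z'|)^d)$.
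\end{proof}

\section{Proof of Theorem \ref{thm:proj}}\label{sec:proj}

We work with three lengths,
\begin{align}
T=U^{1/16},\qquad\rho=\lfloor U^{1/8}\rfloor,\qquad\omega=\lfloor U^{1/4}\rfloor.
\end{align}
Define $N$ and $\tilde N$ using the map $P=P_Q$, with a constant $C_*$ fixed in Step 1, and write $f=\log_2N$. The function $f$ is nonincreasing in both variables. The ball condition gives
\begin{align}\label{eq:ball}
f(\alpha,\beta)\le d(U-\beta).
\end{align}

\medskip
\noindent\textbf{Step 1: The effect of one block of digits.}
Suppose that $g=\alpha-\beta\ge\eps U$ is useful and $\alpha+\omega\le U$. Let $K(\alpha,\beta)$ be the number of $z'$ in the $(\alpha+\omega,\beta)$-class of $z$ with $|z'-z|>2^{-\beta-\rho}$. We claim that for each fixed $z$, outside an event of probability $O(2^{-T})$,
\begin{align}\label{eq:kick}
K(\alpha,\beta)\le2^{T-d(\omega-\rho)}\tilde N(\alpha,\beta).
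\end{align}

Condition on the digits of $Q$ in positions at most $g$, and let $Q^-$ be the corresponding partial sum. Then $|Q-Q^-|\lesssim2^{-g}$. Define
\begin{align}
\mathcal S=\{z'\in L:|z'-z|\le\sqrt{2d}\,2^{-\beta},\ |P_{Q^-}(z')-P_{Q^-}(z)|\le C_12^{-\alpha}\},
\end{align}
a set which depends only on $z$ and $Q^-$. By \eqref{eq:T1}, if $C_1$ is large then $\mathcal S$ contains every point counted by $K(\alpha,\beta)$. By \eqref{eq:T1} again, if $C_*$ is large in terms of $C_1$ then $\#\mathcal S\le\tilde N(\alpha,\beta)$.

The digits in positions $g+1,\dots,g+\omega$ are still independent and unbiased. So $Q$ lies within $O(2^{-g-\omega})$ of a polynomial $Q'$ that is uniformly distributed in $Q^-+[0,2^{-g}]^D\subset\cQ_0$. Fix $z'\in\mathcal S$ with $|z'-z|>2^{-\beta-\rho}$. If $z'$ is counted by $K(\alpha,\beta)$, then \eqref{eq:T1} gives $|P_{Q'}(z')-P_{Q'}(z)|\lesssim2^{-\alpha-\omega}$. By \eqref{eq:T2}, this has conditional probability
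\begin{align}
\lesssim\Big(\frac{2^{-\alpha-\omega}}{2^{-g}\,2^{-\beta-\rho}}\Big)^d=2^{-d(\omega-\rho)}.
\end{align}
Summing over $\mathcal S$ and applying Markov's inequality proves the claim.

Apply Lemma \ref{lem:typical} for each value of $Q$, and take a union bound. Outside an event of probability $O(U^42^{-T})$, which is at most $2^{-T/2}$ for large $U$, the pair $(z,Q)$ satisfies every instance of \eqref{eq:sub}--\eqref{eq:double} and \eqref{eq:kick}. Fix such a pair. The rest of the proof is deterministic.

\medskip
\noindent\textbf{Step 2: Branching fibers give an evenly spread image.}
Call $\beta\in\rho\mathbb Z\cap[0,U-\rho]$ \emph{active} if
\begin{align}
f(U,\beta)-f(U,\beta+\rho)\ge3T.
\end{align}
Suppose that $\beta$ is active, that $\alpha-\beta\ge\eps U$ is useful, and that $\alpha+\omega\le U$. We claim that for every integer $0\le\beta_0\le\beta$,
\begin{align}\label{eq:flat}
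f(\alpha,\beta_0)-f(\alpha+\omega,\beta_0)\ge d(\omega-\rho)-3T-1.
\end{align}

Indeed, \eqref{eq:sub} transfers activity to the coarser resolution $\alpha+\omega$:
\begin{align}
N(\alpha+\omega,\beta+\rho)\le2^{-2T}N(\alpha+\omega,\beta).
\end{align}
Split the $(\alpha+\omega,\beta)$-class of $z$ according to the distance from $z$. By \eqref{eq:kick} and \eqref{eq:double},
\begin{align}
N(\alpha+\omega,\beta)&\le\tilde N(\alpha+\omega,\beta+\rho)+K(\alpha,\beta)\\
&\le2^{-T}N(\alpha+\omega,\beta)+2^{2T-d(\omega-\rho)}N(\alpha,\beta).\nonumber
\end{align}
Absorbing the first term gives $f(\alpha,\beta)-f(\alpha+\omega,\beta)\ge d(\omega-\rho)-2T-1$. One more application of \eqref{eq:sub} replaces $\beta$ by $\beta_0$ at the cost of $T$. This is \eqref{eq:flat}.

\medskip
\noindent\textbf{Step 3: Locating many active scales.}
Let $\beta_0$ be the least nonnegative multiple of $\rho$ for which $[\beta_0,\beta_0+\eps U]$ contains at least $\sqrt U$ active scales. If there is none, let $\beta_0$ be the largest multiple of $\rho$ in $[0,U]$. In either case there are $O(\sqrt U/\eps)$ active scales below $\beta_0$. By \eqref{eq:lip}, $f(U,\cdot)$ drops by at most $2d\rho+T$ across each of them. It drops by less than $3T$ across each of the at most $U/\rho$ other steps. Therefore
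\begin{align}\label{eq:start}
f(U,0)\le f(U,\beta_0)+O\big(\rho\sqrt U/\eps+TU/\rho\big)=f(U,\beta_0)+o(U).
\end{align}

\medskip
\noindent\textbf{Step 4: Using the ball condition.}
We show that
\begin{align}\label{eq:end}
f(U,\beta_0)\le3d\eps U.
\end{align}
If $\beta_0\ge(1-3\eps)U$, this is \eqref{eq:ball}. Otherwise $[\beta_0,\beta_0+\eps U]$ contains $\sqrt U$ active scales. They are $\rho$-separated and $\rho/J\to\infty$, so we may choose active $\beta_1,\dots,\beta_J$ among them at mutual distance at least $10\sqrt U$.

By Lemma \ref{lem:G}(ii), all but $U/\log U$ integers $\alpha\in[\beta_0+2\eps U,U-\omega]$ have some $\alpha-\beta_j$ useful. Since $\alpha-\beta_j\ge\eps U$, each of these $\alpha$ satisfies \eqref{eq:flat}. Some residue class modulo $\omega$ contains at least
\begin{align}
\frac{(1-2\eps)U-\beta_0-o(U)}\omega
\end{align}
of them, and the corresponding intervals $(\alpha,\alpha+\omega]$ are disjoint. Sum \eqref{eq:flat} over this class. Since $\rho$ and $T$ are $o(\omega)$, monotonicity of $f$ and \eqref{eq:ball} give
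\begin{align}
f(U,\beta_0)\le d(U-\beta_0)-d\big((1-2\eps)U-\beta_0\big)+o(U)=2d\eps U+o(U).
\end{align}
This proves \eqref{eq:end}.

Since $C_*\ge4$, the quantity in Theorem \ref{thm:proj} is at most $\tilde N(U,0)$. By \eqref{eq:double}, \eqref{eq:start} and \eqref{eq:end}, we have $\log_2\tilde N(U,0)\le3d\eps U+o(U)\le4d\eps U$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Choosing the rate}

Call a rate $k$ \emph{compatible} with $X$ if for every $0<\eps<1/10$ and all large $U$, the integer $m=\lceil5k(U)/\eps\rceil$ satisfies
\begin{align}\label{eq:compat}
\|X\|_{C^{m+1}}\le U\qquad\text{and}\qquad2^{-U}\le\delta_m,
\end{align}
where $\delta_m$ comes from Lemma \ref{lem:freeze}.

For part (a), take the constant rate $k=2r+1$. Then $m$ does not depend on $U$, so $k$ is compatible with every $X\in\bX$.

For part (b), write $\cK\subset\bigcup_j\cK_j$ with $\cK_j$ compact and increasing. Choose an increasing sequence $R_j\ge e^{e^j}$ such that $R_j\ge1/\delta_m$ for $2\le m\le j^2$, and $R_j\ge\|X\|_{C^{j^2+1}}$ for $X\in\cK_j$. Let $k(U)$ be the largest $j$ with $R_j\le U$, or $1$ if there is none. This is a rate with $k(\infty)=\infty$. It is compatible with each $X\in\cK$, since eventually $m\le k(U)^2$ and $X\in\cK_{k(U)}$.

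In both cases we define $q$ and $\cT$ by Definition \ref{def:q}, with $g_0$ large. By Lemma \ref{lem:q}(i), $q$ has the stated regularity, $\|q\|_{C^r}<\eta$, and $|\cT|\ge1-\eta$.

\subsection{The discretized estimate}

Let $k$ be compatible with $X$. We may assume that $L$ is nonempty, $\eps<1/10$ and $\|X\|_\infty\le1/\eps$. It suffices to prove \eqref{eq:main} with $(4d+4)\eps$ in place of $\eps$. Put
\begin{align}
\lambda=U^{-A},\qquad m=\Big\lceil\frac{5k(U)}\eps\Big\rceil,\qquad h=\Big\lfloor\frac{\eps U}{2k(U)}\Big\rfloor,\qquad\tau=2^{-h}.
\end{align}
For large $U$ we have $m=O_{k,\eps}(\log\log U)$ and
\begin{align}\label{eq:params}
\delta^\eps\le\tau\le1/U,\qquad(2\tau)^{m+1}\le\delta^2.
\end{align}
For $z\in L$ let $Y_z=\{t\in\cT:\ell_z(t)\in E\}$, so $|Y_z|\ge\lambda$.

\medskip
\noindent\textbf{Step 1: Discarding bad pairs.}
Partition $[0,1)$ into dyadic intervals $I$ of length $\tau$, and put $t_I=\inf I-\tau$. Let $P_{I,Q}$ be the map \eqref{eq:PQ} with $t_0=t_I$. Call $(z,t)\in L\times I$ \emph{bad} if
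\begin{align}
\#\{z'\in L:|P_{I,Q_U(t)}(z')-P_{I,Q_U(t)}(z)|\le\delta\}>\delta^{-4d\eps}.
\end{align}
Give $L\times[0,1)$ the product of counting measure and Lebesgue measure. By Lemma \ref{lem:q}(iii) and Theorem \ref{thm:proj}, the bad pairs have measure at most $2^{-U^{1/16}/2}\#L\le\frac12\lambda\#L$. So the pairs $(z,t)$ with $t\in Y_z$ which are not bad have measure at least $\frac12\lambda\#L$.

\medskip
\noindent\textbf{Step 2: Fixing one value of the perturbation.}
Let $M=2^{O(U/\log U)}$ be the number of values of $Q_U$, and put $\lambda_1=\lambda/(4M)$. The sets $\Gamma=\{t\in I:Q_U(t)=b\}$ partition $[0,1)$ into at most $M/\tau$ pieces. On each piece, whether $(z,t)$ is bad depends only on $z$. Hence there is a piece $\Gamma$, with interval $I$ and value $b$, such that
\begin{align}
\sum_{z\text{ not bad on }\Gamma}|Y_z\cap\Gamma|\ge2\lambda_1\tau\#L.
\end{align}
Each term is at most $\tau$. So there is a set $L'$ of at least $\lambda_1\#L$ points which are not bad on $\Gamma$ and satisfy $|Y_z\cap\Gamma|\ge\lambda_1\tau$. Let $L''\subset L'$ be a maximal subset whose images under $P_{I,b}$ are more than $\delta$ apart. Since no point of $L''$ is bad,
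\begin{align}\label{eq:Lpp}
\#L''\ge\delta^{4d\eps}\#L'\ge\delta^{4d\eps}\lambda_1\#L.
\end{align}

\medskip
\noindent\textbf{Step 3: Freezing.}
For $z=(v,\xi)\in L''$, let $p_z$ be the Taylor polynomial of degree $m$ at $s=0$ of
\begin{align}
s\mapsto X(v+\nabla b(\xi),\,t_I+\tau s,\,\xi).
\end{align}
The values $p_z(0)=P_{I,b}(z)$ are $\delta$-separated and have norm at most $1/\eps\le m$. By \eqref{eq:compat} and \eqref{eq:params}, the other coefficients have norm at most $1$, and the Taylor error on $[0,2]$ is $O(U\delta^2)$. If $t=t_I+\tau s\in Y_z\cap\Gamma$, then $s\in[1,2]$, and Lemma \ref{lem:q}(ii) gives
\begin{align}
|X^q(v,t,\xi)-p_z(s)|\lesssim\delta.
\end{align}

Let $E^+$ be the $C\delta$-neighborhood of $E$, with $C$ large, and set
\begin{align}
F=\{(x,s)\in\R^d\times[1,2]:(x,t_I+\tau s)\in E^+\}.
\end{align}
Since $E$ is a union of $\delta$-cubes, $|F|\lesssim|E|/\tau$. The hypotheses of Lemma \ref{lem:freeze} hold with density $\lambda_1$. Together with \eqref{eq:Lpp}, it gives
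\begin{align}
|E|\gtrsim\tau\,\delta^{1/m}\,\lambda_1^{md+2}\,\delta^{4d\eps}\,\delta^d\#L.
\end{align}
Here $\tau\ge\delta^\eps$ and $1/m\le\eps$. Also
\begin{align}
\log(1/\lambda_1^{md+2})\lesssim_{k,\eps,A}\frac{U\log\log U}{\log U}=o(U).
\end{align}
Therefore $|E|\ge\delta^{(4d+4)\eps}\delta^d\#L$ for large $U$. This proves \eqref{eq:main}.

\subsection{From the discretized estimate to dimension}

Let $Z\subset\cZ$ be nonempty and $K=\bigcup_{z\in Z}\ell_z$. The set $K$ is a Lipschitz image of $Z\times[0,1]$, so $\dimH K\le\min(\dimH Z+1,n)$. It contains a curve, so $\dimH K\ge1$. It remains to show that $\dimH K\ge s+1$ whenever $0<s\le d$ and $\mathcal H^s_\infty(Z)>0$.

Let $\sigma>\dimH K$ and $\eps>0$, and let $U_0$ be large. Cover $K$ by dyadic cubes of side at most $2^{-U_0}$ whose side lengths $r_i$ satisfy $\sum_ir_i^\sigma\le1$. Let $E_U$ be the union of those of side $2^{-U}$, so $|E_U|\le2^{-U(n-\sigma)}$. Put
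\begin{align}
Z_U=\big\{z\in Z:|\{t\in\cT:\ell_z(t)\in E_U\}|\ge U^{-2}\big\}.
\end{align}
Since $\sum_{U\ge U_0}U^{-2}<1/2\le|\cT|$, the sets $Z_U$ with $U\ge U_0$ cover $Z$. By subadditivity, one of them has $\mathcal H^s_\infty(Z_U)\ge U^{-2}\mathcal H^s_\infty(Z)$. Lemma \ref{lem:frostman} and \eqref{eq:main} give
\begin{align}
2^{-U(n-\sigma)}\ge|E_U|\gtrsim U^{-2}\,\mathcal H^s_\infty(Z)\,2^{-U(\eps+d-s)}.
\end{align}
Letting $U_0\to\infty$ yields $\sigma\ge s+1-\eps$. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Corollary \ref{cor:generic}}\label{sec:generic}

\subsection{Translates of compact sets}

Write $X_\psi=v-\nabla_\xi\psi$. Then $X_\psi\in\bX$ and $X_\psi^q=X_{\psi-q}$. The first assertion of (i) is therefore a case of Theorem \ref{thm:main}(b).

A set is Haar null \cite{Chr72} if it lies in a Borel set all of whose translates are null for some Borel probability measure $\mu$. Let $\mu$ be any such measure on $\Psi$, and let $\mathcal U\subset\Psi$ be open and nonempty. Since $\mu$ is tight, there is a compact set of positive measure which has a translate inside $\mathcal U$. A further small translate stays in $\mathcal U$ and consists of incompressible phases. So the incompressible phases in $\mathcal U$ contain a translate of a set of positive $\mu$-measure. This proves (i).

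\subsection{Residual families}

For $j\ge1$, let $\mathcal U_j$ be the interior of the set of families in $\bX$ with the following property. There is a dyadic $\delta<1/j$ such that
\begin{align}\label{eq:Uj}
|E|\ge\delta^{1/j}\delta^d\#L
\end{align}
whenever $L$ satisfies the ball condition, $E$ is a union of $\delta$-cubes, and $|\{t\in[0,1]:\ell_z(t)\in E\}|\ge1/j$ for every $z\in L$.

We claim that $\mathcal U_j$ is dense. Given $X\in\bX$, extend it smoothly to a larger domain, and apply Theorem \ref{thm:main}(b) with $\cK=\{X\}$ and $\eta\le1/(2j)$. Taking $r$ large and $\eta$ small, we may make $X^q\in\bX$ as close to $X$ as we wish. Choose $\delta$ so small that \eqref{eq:main} holds with $\eps=1/(2j)$ and $A=1$, and so that $U\ge2j$. Any family within uniform distance $\delta$ of $X^q$ then satisfies \eqref{eq:Uj}, provided $\delta$ is small enough in terms of $j$. To see this, apply \eqref{eq:main} to $E$ together with its neighboring cubes. Hence $X^q\in\mathcal U_j$, and the claim follows. The same argument works within $\Psi$.

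Now fix a family in the residual set $\bigcap_j\mathcal U_j$. Suppose that $0<s\le d$ and $\mathcal H^s_\infty(Z)>0$. Cover $\bigcup_{z\in Z}\ell_z$ by countably many compact sets $K_i$. Each curve spends a positive measure of times in some $K_i$. So there are $i$ and $j_0$ for which
\begin{align}
Z'=\big\{z\in Z:|\{t:\ell_z(t)\in K_i\}|\ge1/j_0\big\}
\end{align}
has positive $s$-dimensional content. For $j\ge j_0$, apply Lemma \ref{lem:frostman} to $Z'$ at the scale $\delta$ provided by $\mathcal U_j$. By \eqref{eq:Uj}, the set $K_i$ meets $\gtrsim\mathcal H^s_\infty(Z')\,\delta^{-(s+1)+1/j}$ cubes of side $\delta$. Letting $j\to\infty$, we find that $K_i$ has upper box dimension at least $s+1$. Since the cover was arbitrary, the union has packing dimension at least $s+1$. The case $\dimH Z=0$ is trivial, so this proves (ii). \qed

\begin{thebibliography}{GGNSZ26}

\bibitem[Bou91a]{Bou91} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991), 321--374.

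\bibitem[Bou91b]{Bou91b} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991), 147--187.

\bibitem[BG11]{BG11} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem[Chr72]{Chr72} J. P. R. Christensen, \emph{On sets of Haar measure zero in abelian Polish groups}, Israel J. Math. 13 (1972), 255--260.

\bibitem[CSWZ26]{CSWZ26} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem[Du26]{Du26} J. Du, \emph{A fraction dimensional Kakeya compression}, arXiv:2610.05404.

\bibitem[FO14]{FO14} K. F\"assler and T. Orponen, \emph{On restricted families of projections in $\R^3$}, Proc. Lond. Math. Soc. 109 (2014), 353--381.

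\bibitem[GGNSZ26]{GGNSZ26} S. Guo, L. Guth, A. Nadjimzadah, M. Shen and R. Zhang, \emph{Curved Kakeya problems and the projective geometry of paths}, arXiv:2607.27629.

\bibitem[GLX25]{GLX25} S. Guo, D. Liu and Y. Xi, \emph{Curved Kakeya sets for generic phases in odd dimensions}, arXiv:2508.17706.

\bibitem[Kau68]{Kau68} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.

\bibitem[McD89]{McD89} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.

\bibitem[Nad25]{Nad25} A. Nadjimzadah, \emph{New curved Kakeya estimates}, arXiv:2503.15760.

\bibitem[Nad26]{Nad26} A. Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets}, arXiv:2609.06299.

\bibitem[Ope26]{Ope26} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 25, 2026, \url{github.com/openai/math}.

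\bibitem[Sog91]{Sog91} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991), 349--376.

\bibitem[Tao99]{Tao99} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999), 363--375.

\bibitem[WZ25]{WZ25} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem[Wan26]{Wan26} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

\bibitem[Wis05]{Wis05} L. Wisewell, \emph{Kakeya sets of curves}, Geom. Funct. Anal. 15 (2005), 1319--1362.

\end{thebibliography}

\end{document}
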